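\documentclass[a4paper,11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\A}{\mathcal A}
\newcommand{\N}{\mathcal N}
\newcommand{\F}{\mathcal F}
\newcommand{\T}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\one}{\mathbf 1}

\title{Scattering for the mass-critical stochastic nonlinear Schr\"odinger equation on $\R^d$: noise of arbitrary size}
\author{Claude}
\date{Autonomous unpublished manuscript}

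\begin{document}
\maketitle

\begin{abstract}
We prove that the defocusing mass-critical nonlinear Schr\"odinger equation with conservative multiplicative noise obeys Strichartz bounds on the whole time half-line and scatters almost surely, in every dimension and for all $L^2$ data. The noise need not be small, decaying in time, or smooth in space. Its pointwise variance only has to be bounded and to satisfy a scale-critical integrability condition. The bounds can fail as soon as the variance decays more slowly than $|x|^{-2}$.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Main result}

This article determines the long time behaviour of solutions to
\begin{equation}\label{snls}
i\partial_tu+\Delta u=|u|^{4/d}u+u\circ\frac{dW}{dt},\qquad u(0)=f\in L^2(\R^d),\quad d\ge1,
\end{equation}
where $\circ$ is the Stratonovich product. For a function $\varpi\ge0$ on $\R^d$, put
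\[
[\varpi]=\int_\R\la x\ra\varpi(x)\,dx\quad(d=1),\qquad[\varpi]=\|\varpi\|_{L^{d/2}}\quad(d\ge2).
\]

\begin{assumption}\label{noise}
$W=\sum_kV_k(x)B_k(t)$, where the $B_k$ are independent $(\F_t)$-Brownian motions and the $V_k$ are real measurable functions. The variance $F=\sum_kV_k^2$ is bounded, and $[F]<\infty$.
\end{assumption}

In every dimension this holds if $F\le C\la x\ra^{-2-\eps}$, however large $C$ is.

We write $\|\cdot\|$ for the $L^2_x$ norm, and set $S(t)=e^{it\Delta}$, $\alpha=1+\frac4d$, $p=\alpha+1$ and $\N(u)=|u|^{\alpha-1}u$. For an interval $I$, which is omitted when $I=\R^+$, let
\[
\X(I)=L^p(I\times\R^d),\qquad\Y(I)=L^{p'}(I\times\R^d),\qquad\|u\|_{\A(I)}=\|F^{1/2}u\|_{L^2(I\times\R^d)}.
\]
Then $\|\N(u)\|_\Y=\|u\|_\X^\alpha$. A pair $(q,r)\in[2,\infty]^2$ is admissible if $\frac2q+\frac dr=\frac d2$ and $(q,r)\ne(2,\infty)$. A solution of \eqref{snls} is an adapted process, with paths continuous in $L^2$ and locally in $\X$, such that
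\begin{equation}\label{duhamel}
u(t)=S(t)f-\int_0^tS(t-s)\big(i\N(u)+\tfrac12Fu\big)ds-i\sum_k\int_0^tS(t-s)V_ku\,dB_k.
\end{equation}

\begin{thm}\label{main}
Let $d\ge1$ and let Assumption~\ref{noise} hold. For every $f\in L^2$, equation \eqref{snls} has a unique global solution, and $\|u(t)\|=\|f\|$. For every $M$ and every admissible pair with $q,r<\infty$, there is $c=c(M,q,d,W)>0$ such that
\begin{equation}\label{tail}
\PP\big(\|u\|_{L^q(\R^+;L^r)}>\lambda\|f\|\big)\le2e^{-c\lambda^q},\qquad
\PP\big(\|u\|_{\A}>\lambda\|f\|\big)\le2e^{-c\lambda^2}
\end{equation}
whenever $\|f\|\le M$ and $\lambda>0$. Moreover, there is a random $u_+\in L^2$ such that
\[
\|u(t)-S(t)u_+\|\to0\qquad(t\to\infty)
\]
almost surely and in $L^\rho_\omega$ for every $\rho<\infty$.
\end{thm}

The decay rate $|x|^{-2}$ is the threshold for \eqref{tail}.

\begin{prop}[Sharpness]\label{sharp}
Let $d\ge1$ and let $\vartheta:\R^+\to[1,\infty)$ increase to infinity. There is a smooth bounded $V$ with $V(x)^2\le\vartheta(|x|)\la x\ra^{-2}$ such that, for $W=VB_1$ and $q=r=p$, the first bound in \eqref{tail} fails for every choice of $M,c>0$.
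\end{prop}

\begin{rem}
By conditioning, Theorem~\ref{main} extends to all $\F_0$-measurable data. Existence, uniqueness and almost sure scattering require no moment of $\|f\|$.
\end{rem}

\begin{rem}
The sign of the nonlinearity enters only through Dodson's theorem. Using \cite{DoF} instead, the same proof treats the focusing equation when the mass $M^2$ is below that of the ground state if $d\ge2$, and below half of it if $d=1$. The factor one half comes from an odd reflection in Section~\ref{sec:dnls}.
\end{rem}

\begin{rem}
We do not treat the borderline $F\sim|x|^{-2}$ or unbounded $F$. Proposition~\ref{sharp} concerns the uniform bound \eqref{tail}; it does not assert that some individual solution fails to scatter.
\end{rem}

The $L^2$ theory of stochastic NLS goes back to de Bouard and Debussche \cite{dBD}. Fan and Xu \cite{FX} proved global well-posedness of \eqref{snls} for $d=1$ and smooth, rapidly decaying noise, with a bound in $L^\rho_\omega L^5(0,T;L^{10})$ that depends on $T$. Theorem~\ref{main} contains their theorem and allows $T=\infty$. Zhang \cite{Zh} proved global well-posedness in all dimensions.

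Scattering was known for noise that decays in time: see \cite{HRZ,Zh} for finite total quadratic variation, \cite{LXYZ} for an energy-critical analogue with jumps, and \cite{FZ} for arbitrarily slow polynomial decay when $d=3$. Non-conservative noise can produce scattering by a different mechanism \cite{SZZ}. For the conservative, time-stationary model \eqref{snls}, the best result we know is that of Fan, Xu and Zhao \cite{FXZ}. It treats $d=3$, non-endpoint pairs, and a Schwartz profile that is small in terms of the mass. They note that large noise and the endpoint $q=2$ are beyond their method. Theorem~\ref{main} covers both, as well as dimensions one and two.

\subsection{Construction of the solution and the global bound}

If $F=0$, Theorem~\ref{main} reduces to Dodson's theorem, so we assume $F\ne0$. Following \cite{FZ,FXZ}, we put the It\^o correction into the propagator. Let $U(t)=e^{t(i\Delta-F/2)}$ and
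\[
D[G](t)=-i\int_0^tU(t-s)G(s)\,ds,\qquad Z[u](t)=-i\sum_k\int_0^tU(t-s)V_ku(s)\,dB_k(s).
\]
We write $D_0$ for $D$ with $S$ in place of $U$. Then \eqref{duhamel} is equivalent to
\begin{equation}\label{damped}
u=Uf+D[\N(u)]+Z[u].
\end{equation}

\begin{prop}[Local theory]\label{local}
For every $f\in L^2$ there is a unique maximal solution, defined on $[0,\tau_*)$. It conserves mass and has the strong Markov property, and $\|u\|_{\X(0,\tau_*)}=\infty$ on $\{\tau_*<\infty\}$.
\end{prop}

Put $\pi_L(f)=\PP(\|u\|_{\X(0,\tau_*)}\le L)$. Since the mass is conserved and the noise is stationary, it is enough to bound the solution with a small but uniform probability.

\begin{thm}\label{positive}
For every $M$ there are $L,\kappa>0$ such that $\pi_L(f)\ge\kappa$ whenever $\|f\|\le M$.
\end{thm}

We prove this by induction on the mass, in the spirit of Bourgain \cite{Bo}. If a definite part of the solution has bounded position and frequency, then with positive probability the noise lets that part disperse, and the remainder has smaller mass. If there is never such a part, then $Z[u]$ is small in $\X$, and $u$ follows a deterministic damped equation.

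\subsection{Key ingredients}

Implicit constants may depend on $d$, the noise and the exponents.

\begin{prop}[Damped propagator]\label{propU}
The following hold.
\begin{enumerate}
\item For every admissible pair, $\|Uf+D[G]\|_{L^q_tL^r_x\cap\A}\lesssim\|f\|+\|G\|_\Y$.
\item For every $\eps>0$ there is a finite rank orthogonal projection $\Pi$ on $L^2$ such that $\|(1-\Pi)F^{1/2}Uf\|_{L^2_tL^2_x}\le\eps\|f\|$ for all $f$.
\item For every $g\in L^2$, as $s\to\infty$, $S(-s)U(s)g$ converges in $L^2$ and $\|U(\cdot)S(s)g\|_{\X\cap\A}\to0$.
\end{enumerate}
\end{prop}

When $d=1$, a free wave typically has infinite $\A$ norm. So the damping cannot be treated as a perturbation, even for small noise. The next estimate removes the smallness condition at the linear level.

\begin{prop}[Linear stochastic equation]\label{propZ}
Let $\tau\le\infty$ be a stopping time and $G$ a progressively measurable process. If a continuous adapted $w$ satisfies $w=Uf+D[G]+Z[w]$ on $[0,\tau)$, then for every admissible pair with $r<\infty$,
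\[
\|w\|_{L^2_\omega\A(0,\tau)}+\|w-Uf\|_{L^2_\omega L^q(0,\tau;L^r)}\lesssim\|Uf\|_\A+\|G\|_{L^2_\omega\Y(0,\tau)}.
\]
If $G\in L^2_\omega\Y$, such a $w$ exists on $\R^+$.
\end{prop}

\begin{prop}[Damped NLS]\label{propD}
For every $M$ there are $K_1,\eta>0$ with the following property. If $T\le\infty$ and $u\in\X(0,T)$ satisfies $u=Uf+D[\N(u)]+e$ with $\|f\|\le M$ and $\|e\|_{\X(0,T)}\le\eta$, then $\|u\|_{\X(0,T)}\le K_1$.
\end{prop}

\begin{prop}[Weakly small solutions]\label{propW}
For all $M,K,\eps>0$ there are $\delta>0$ and finitely many $\psi_l\in L^2$ with the following property. Let $u$ be a solution with $\|f\|\le M$, and let $\sigma\le\tau_*$ be a stopping time. Suppose that almost surely $\|u\|_{\X(0,\sigma)}\le K$, $\|u\|_{\A(0,\sigma)}\le K$, and $\max_l|\la u(t),\psi_l\ra|\le\delta$ for $t<\sigma$. Then $\E\|Z[u]\|_{\X(0,\sigma)}\le\eps$.
\end{prop}

Let $\Psi(t)$ be the flow of \eqref{snls} with $W=0$. Fix an orthonormal basis $(b_l)$ of $L^2$. The norm $\|g\|_w=\sum_l2^{-l}|\la g,b_l\ra|$ metrises weak convergence on bounded sets.

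\begin{prop}[Weak support]\label{propS}
For every $M$ there are $T,K>0$ with the following property. If $\|f_n\|\le M$, $f_n\rightharpoonup\phi$ and $\eps>0$, then the solutions $u_n$ with data $f_n$ satisfy
\[
\liminf_{n\to\infty}\PP\big(\tau_*>T,\ \|u_n\|_{\X(0,T)}\le K,\ \|u_n(T)-\Psi(T)\phi\|_w\le\eps\big)>0.
\]
\end{prop}

\subsection{Structure of the article}

Section~\ref{sec:pre} collects standard tools. Sections~\ref{sec:ind} and~\ref{sec:main} deduce the two theorems from the propositions above. Sections~\ref{sec:U}--\ref{sec:supp} prove the five key ingredients, and Section~\ref{sec:sharp} proves sharpness. The perturbative arguments, including the proof of Proposition~\ref{local}, are in the appendix.

\section{Preliminaries}\label{sec:pre}

\subsection{Strichartz and smoothing estimates}

We use the homogeneous and inhomogeneous Strichartz estimates for $S$ with all admissible pairs \cite{KT}, and the local smoothing estimates (see \cite{CS})
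\[
\big\||\nabla|^{1/2}Sf\big\|_{L^2(\R\times\{|x|<R\})}\lesssim_R\|f\|,\qquad\|\la x\ra^{-1}Sf\|_{L^2(0,1;H^{1/2})}\lesssim\|f\|.
\]
Let $P_{\le N}$ be a smooth radial Fourier cutoff, equal to $1$ for $|\xi|\le N$ and to $0$ for $|\xi|\ge2N$, and let $P_{>N}=1-P_{\le N}$. Plancherel's theorem in $t$ gives
\begin{equation}\label{supx}
\sup_x\|SP_{>N}f(x)\|_{L^2_t}\lesssim N^{-1/2}\|f\|\quad(d=1),\qquad\sup_x\|Sf(x)\|_{L^2_t}\lesssim\|f\|\quad(d=2).
\end{equation}
Together with the endpoint Strichartz estimate, this shows that $\|\varpi^{1/2}Sf\|_{L^2_{t,x}}\lesssim[\varpi]^{1/2}\|f\|$ for $d\ge2$. We apply this to $F\one_{|x|>R}$, and local smoothing to the rest of $F$. In all dimensions we obtain
\begin{equation}\label{high}
\|SP_{>N}f\|_{\A(\R)}\le\nu(N)\|f\|,\qquad\lim_{N\to\infty}\nu(N)=0.
\end{equation}
Here $\nu(N)\lesssim N^{-1/2}$ if $d=1$. If $d\ge2$, then $\nu$ is bounded and we may take $N=0$, that is, omit the cutoff.

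We use the Christ--Kiselev lemma \cite{CK} in the following form.

\begin{lem}\label{CK}
Let $I=[0,T)$ and $1\le a<b$. Let $|\cdot|_E$ be a lower semicontinuous, possibly infinite, seminorm on $L^2$, and $H(t)$ a contraction semigroup with $\|Hg\|_{L^b(I;E)}\le C_1\|g\|$. If $\|w(t)-H(t-s)w(s)\|^a\le\int_s^t\mu$ for all $s<t$ in $I$, where $\mu\ge0$, then
\[
\|w\|_{L^b(I;E)}\lesssim C_1\Big(\|w(0)\|+\big(\textstyle\int_I\mu\big)^{1/a}\Big).
\]
\end{lem}

\begin{proof}
Normalise $\int_I\mu=1$, and take nested partitions of $I$ into $2^n$ intervals of $\mu$-measure $2^{-n}$. On an interval of level $n$ with left endpoint $s$, put $w_n(t)=H(t-s)w(s)$. Then $w_n\to w$ uniformly in $L^2$, and $\|w_{n+1}-w_n\|_{L^b(I;E)}\le C_12^{n/b-n/a}$, which is summable.
\end{proof}

\subsection{Burkholder's inequality}

Hilbert spaces, the spaces $L^q_tL^r_x$ with $2\le q,r<\infty$, and their finite intersections have martingale type $2$. In such a space $E$, martingale differences satisfy $\E\|\sum d_j\|_E^2\lesssim\sum\E\|d_j\|_E^2$, and for $\rho\ge2$ one has (see \cite{Br})
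\begin{equation}\label{BDG}
\E\Big\|\sum_k\int g_k\,dB_k\Big\|_E^\rho\lesssim\E\Big(\int\sum_k\|g_k\|_E^2\,ds\Big)^{\rho/2}.
\end{equation}
As in \cite{BM}, we apply this to the space-time functions $\one_{t>s}H(t-s)g_k(s)$. If a contraction semigroup satisfies $\|Hg\|_{L^q_tL^r_x}\lesssim\|g\|$, the result is
\begin{equation}\label{stochstr}
\E\Big\|\sum_k\int_0^tH(t-s)g_k\,dB_k\Big\|_{L^q_tL^r_x}^2\lesssim\E\int\sum_k\|g_k\|^2ds.
\end{equation}
For $(q,r)=(\infty,2)$ this also holds, and the paths are continuous \cite{HS}.

\subsection{Dodson's theorem and stability}

\begin{thm}[Dodson \cite{Do}]\label{dodson}
For every $d\ge1$ the flow $\Psi$ is global on $L^2$, and $\|\Psi(\cdot)f\|_\X\le K_0(M)$ for $\|f\|\le M$. Moreover, $S(-t)\Psi(t)f$ converges in $L^2$ as $t\to\infty$.
\end{thm}

The next lemma is proved in the appendix.

\begin{lem}\label{stab}
Let $\tau$ be a stopping time, and let $u,v$ be adapted, with paths in $\X(0,t)$ for $t<\tau$. Suppose that for all stopping times $\sigma\le\tau$,
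\[
\|u-v\|_{L^2_\omega\X(0,\sigma)}\le\eps+C_0\|\N(u)-\N(v)\|_{L^2_\omega\Y(0,\sigma)}.
\]
Then $\PP(\|v\|_{\X(0,\tau)}\le K,\ \|u-v\|_{\X(0,\tau)}>\delta)\le C(K,\delta,C_0)\eps^2$ for all $K,\delta>0$.
\end{lem}

For deterministic functions, this event is empty once $\eps$ is small. In particular there is $\eta_0(M)\in(0,1)$ such that, on any interval $[0,T)$ and for $\|f\|\le M$,
\begin{equation}\label{FXbound}
u=Sf+D_0[\N(u)]+e,\quad\|e\|_{\X(0,T)}\le\eta_0(M)\quad\Longrightarrow\quad\|u\|_{\X(0,T)}\le K_0(M)+1.
\end{equation}
This way of using Theorem~\ref{dodson}, with the error in the integral equation, is taken from \cite{FX}.

\section{Proof of Theorem~\ref{positive}}\label{sec:ind}

Call $M\ge0$ \emph{good} if the conclusion of Theorem~\ref{positive} holds for $M$. For a good $M$, apply the strong Markov property at the times when $\|u\|^p_{\X(0,t)}$ reaches a multiple of $(L+1)^p$. This gives
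\begin{equation}\label{geom}
\PP\big(\|u\|_{\X(0,\tau_*)}^p>n(L+1)^p\big)\le(1-\kappa)^n\qquad(\|f\|\le M),
\end{equation}
and in particular $\tau_*=\infty$ almost surely.

Suppose that the supremum $M_c$ of the good numbers is finite, and put $M=M_c+1$. Call a sequence $(f_n)$ with $\|f_n\|\le M$ \emph{bad} if $\limsup\|f_n\|\le M_c$ and $\pi_L(f_n)\to0$ for every $L$. Bad sequences exist, since $M_c+1/n$ is not good. The first lemma produces new bad sequences from old ones.

\begin{lem}\label{select}
Let $(f_n)$ be bad, with solutions $u_n$. Let $\sigma_n$ be stopping times and $E_n\in\F_{\sigma_n}$ events with $\liminf\PP(E_n)>0$. Suppose that $\sigma_n<\tau_*$ and $\|u_n\|_{\X(0,\sigma_n)}\le K$ on $E_n$. Then, for every $m$ and all large $n$, the random variable $u_n(\sigma_n)$ takes on $E_n$ a value $g$ with $\|g\|=\|f_n\|$ and $\pi_m(g)<1/m$.
\end{lem}

\begin{proof}
By the strong Markov property, $\E[\one_{E_n}\pi_m(u_n(\sigma_n))]\le\pi_{K+m}(f_n)\to0$.
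\end{proof}

\begin{lem}\label{null}
Every bad sequence converges weakly to zero.
\end{lem}

\begin{proof}
Otherwise some bad sequence converges weakly to $\phi\ne0$. For each $m$, apply Proposition~\ref{propS} with $\eps=1/m$, and then Lemma~\ref{select} with $n\ge m$. This yields a bad sequence converging weakly to $\Psi(T)\phi$. By iteration, each $\phi_j=\Psi(jT)\phi$ is the weak limit of a bad sequence. Theorem~\ref{dodson} and Proposition~\ref{propU}(1),(3) give
\begin{equation}\label{gone}
\|U\phi_j\|_{\X\cap\A}\to0,\qquad\|\phi_j\|=\|\phi\|.
\end{equation}

The number $M_1=(M_c^2-\frac12\|\phi\|^2)^{1/2}$ is good. By \eqref{geom} there is $K'$ such that every solution $v$ with $\|v(0)\|\le M_1$ is global and satisfies $\PP(\|v\|_\X\le K')\ge3/4$. Let $g_n\rightharpoonup\phi_j$ be bad. For large $n$,
\[
\|g_n-\phi_j\|^2=\|g_n\|^2-\|\phi\|^2+o(1)\le M_1^2.
\]
Let $u$ and $v$ be the solutions with data $g_n$ and $g_n-\phi_j$. Proposition~\ref{propZ}, applied to $u-v$, gives the hypothesis of Lemma~\ref{stab} with $\eps=C\|U\phi_j\|_{\X\cap\A}$. By \eqref{gone} we can fix $j$ so that the lemma yields $\pi_{K'+1}(g_n)\ge1/2$ for all large $n$. So $(g_n)$ is not bad, a contradiction.
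\end{proof}

We finish by constructing a bad sequence that does not converge weakly to zero. Take $K_1,\eta$ from Proposition~\ref{propD}. For a solution with $\|f\|\le M$, let $\sigma_1$ be the first time when $\|u\|_{\X(0,t)}=K_1+1$. Here and below $\inf\emptyset=\infty$. By Proposition~\ref{propZ} and Chebyshev's inequality, there is $K=K(M)>K_1+1$ such that $\PP(\|u\|_{\A(0,\sigma_1)}\ge K)\le1/4$.

Take $\delta$ and $\psi_l$ from Proposition~\ref{propW}, with this $K$ and with $\eps=\eta/4$. Let $\sigma_2$ be the first time when $\|u\|_{\A(0,t)}=K$, and $\sigma_3$ the first time when $\max_l|\la u(t),\psi_l\ra|\ge\delta$. Put $\sigma=\sigma_1\wedge\sigma_2\wedge\sigma_3$. The event
\[
E=\big\{\|u\|_{\A(0,\sigma)}<K,\ \|Z[u]\|_{\X(0,\sigma)}\le\eta\big\}\in\F_\sigma
\]
has probability at least $1/2$. On $E$, Proposition~\ref{propD} gives $\|u\|_{\X(0,\sigma)}\le K_1$, and hence $\sigma=\sigma_3$.

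Now let $f$ run through a bad sequence. Then $\PP(E\cap\{\sigma=\infty\})\le\pi_{K_1}(f)\to0$, so Lemma~\ref{select} applies to $E\cap\{\sigma<\infty\}$. It yields a bad sequence $(g_m)$ with $\max_l|\la g_m,\psi_l\ra|\ge\delta$. This contradicts Lemma~\ref{null}, so $M_c=\infty$.\qed

\section{Theorem~\ref{positive} implies Theorem~\ref{main}}\label{sec:main}

Fix $M$. By \eqref{geom}, solutions are global and $\E\|\N(u)\|_\Y^2\le C_M$. Let $\mathcal Z=L^q_tL^r_x\cap\X\cap\A$. Proposition~\ref{propZ} gives $\E\|u\|^2_{\mathcal Z}\le C_M$. We claim that
\begin{equation}\label{half}
\PP\big(\|u\|_{\mathcal Z}\ge C_M'\|f\|\big)\le\tfrac12\qquad(0<\|f\|\le M).
\end{equation}
Only small $f$ needs an argument. Let $\tau$ be the first time when $\|u\|_{\X(0,t)}$ reaches a small constant $\eta$. Proposition~\ref{propZ} gives
\[
\|u\|_{L^2_\omega\mathcal Z(0,\tau)}\lesssim\|f\|+\eta^{\alpha-1}\|u\|_{L^2_\omega\X(0,\tau)},
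\]
and the last term can be absorbed. Hence also $\PP(\tau<\infty)\lesssim\eta^{-2}\|f\|^2$, and \eqref{half} follows. The quantities $\|u\|^q_{L^q_tL^r_x}$ and $\|u\|_\A^2$ are additive in time, and the mass is conserved. So the strong Markov property turns \eqref{half} into \eqref{tail}, as in \eqref{geom}.

For scattering, put $e_T=\sup_{t\ge T}\|u(t)-U(t-T)u(T)\|$. By Proposition~\ref{propU}(1) and \eqref{stochstr},
\[
\E e_T^2\lesssim\E\|u\|_{\X(T,\infty)}^{2\alpha}+\E\|u\|_{\A(T,\infty)}^2\to0.
\]
By Proposition~\ref{propU}(3), $S(-t)U(t-T)u(T)$ converges as $t\to\infty$. Therefore
\[
\limsup_{t,t'\to\infty}\|S(-t)u(t)-S(-t')u(t')\|\le2e_T\qquad\text{for every }T,
\]
so the left side vanishes almost surely. Convergence in $L^\rho_\omega$ follows from mass conservation and dominated convergence.\qed

\section{Proof of Proposition~\ref{propU}}\label{sec:U}

In this section $u=Uf$, and by density we may take $f$ Schwartz when proving estimates. Differentiating the $L^2$ norms of $u$ and $u-Sf$ gives
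\begin{equation}\label{energy}
\|u(t)\|^2+\|u\|^2_{\A(0,t)}=\|f\|^2
\end{equation}
and $\|u(t)-S(t)f\|^2+\|u\|_{\A(0,t)}^2=\operatorname{Re}\int_0^t\la Fu,Sf\ra ds$. The latter identity implies
\begin{equation}\label{passive}
\|Uf\|_\A\le\|Sf\|_\A,\qquad\|Uf-Sf\|_{L^\infty_tL^2_x}\le\|Sf\|_\A.
\end{equation}
Duhamel's formula and the dual of \eqref{high} give
\begin{equation}\label{incr}
\big\|P_{>N}\big(u(t)-S(t-s)u(s)\big)\big\|\le\nu(N)\|u\|_{\A(s,t)}.
\end{equation}

\subsection{The Dirichlet flow in dimension one}

When $d=1$, the damping acts on long waves like a wall at the origin. Let $S_D(t)$ and $Q_{\le N}$ be the analogues of $S(t)$ and $P_{\le N}$ for the Laplacian with a Dirichlet condition at $0$. On each half-line, they are obtained by applying $S(t)$ and $P_{\le N}$ to the odd extension from that half-line. So $S_D$ obeys all Strichartz estimates. Multiplication by $\one_{x>0}$ is bounded on $\dot H^{1/4}$, and hence, in operator norm on $L^2$,
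\begin{equation}\label{leak}
\|P_{>N'}Q_{\le N}\|+\|(1-Q_{\le N'})P_{\le N}\|\lesssim(N/N')^{1/4}.
\end{equation}
The same bound holds for the adjoints. On $\pm x>0$ we have $S_D(t)g=\int_0^\infty e^{-it\xi^2}\sin(|x|\xi)g_\pm(\xi)\,d\xi$, with $\|g_\pm\|\lesssim\|g\|$. Plancherel's theorem in $t$ gives
\begin{equation}\label{dirich}
\|S_Dg(x)\|_{L^2_t}^2\lesssim|x|\,\|g\|^2,\qquad\sup_{x\ne0}\|\partial_xS_DQ_{\le N}g(x)\|^2_{L^2_t}\lesssim N\|g\|^2.
\end{equation}

\subsection{Weighted estimates}

\begin{lem}\label{kato}
For every $\varpi\ge0$ we have $\|\varpi^{1/2}Uf\|_{L^2_{t,x}}\lesssim[\varpi]^{1/2}\|f\|$. If $d=1$, we also have $\|Uf(x)\|_{L^2_t}\lesssim\la x\ra^{1/2}\|f\|$ for every $x$.
\end{lem}

\begin{proof}
If $d\ge3$, then $Fu$ is bounded in $L^2_tL_x^{2d/(d+2)}$ by \eqref{energy} and H\"older's inequality. Thus $U$ obeys every Strichartz estimate, and the endpoint one gives the claim.

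For $d\le2$, fix $\eps>0$. Put $z=\lambda+i\eps=k^2$ with $\operatorname{Im}k>0$, and $\hat u(z)=\int_0^\infty e^{izt}u(t)dt\in H^2$. Then
\begin{equation}\label{resolvent}
(-\Delta-z)\hat u=-if+\tfrac i2F\hat u.
\end{equation}
Let $n(x)=\|\hat u(z,x)\|_{L^2_\lambda}$. By Plancherel's theorem, $\int Fn^2\le2\pi\|f\|^2$. It suffices to prove, uniformly in $\eps$, that $n(x)\lesssim\la x\ra^{1/2}\|f\|$ if $d=1$ and $n(x)\lesssim\|f\|$ if $d=2$.

\emph{The case $d=1$.} Since $F\ne0$, there is $y$ with $|y|\lesssim1$ and $n(y)\lesssim\|f\|$. Let $R_y(z)$ be the resolvent with a Dirichlet condition at $y$. Its kernel is bounded by $\min(|x-y|,|x'-y|)$, and
\[
\hat u(z,x)=e^{ik|x-y|}\hat u(z,y)+R_y(z)\big(-if+\tfrac i2F\hat u\big)(x).
\]
The term $-iR_y(z)f$ is the transform of a Dirichlet wave, to which \eqref{dirich} applies. Hence
\[
n(x)\lesssim n(y)+|x-y|^{1/2}\Big(\|f\|+\int|x'-y|^{1/2}F(x')n(x')\,dx'\Big)\lesssim\la x\ra^{1/2}\|f\|.
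\]

\emph{The case $d=2$.} The constants will depend only on $\|F\|_{L^1}$, so we may take $x=0$. The potential in \eqref{resolvent} is imaginary, so Kato's inequality gives $(-\Delta-|z|)|\hat u|\le|f|$. The operator $-\Delta-|z|$ has the fundamental solution $-\frac14Y_0(|k||y|)$, which is positive for $|k||y|\le1/2$. Testing against a smooth truncation of it to this ball, we obtain
\begin{equation}\label{submean}
|\hat u(z,0)|\lesssim|z|\int_{|k||y|<1}|\hat u(z,y)|\,dy+\int_{|k||y|<1}(|k||y|)^{-1/2}|f(y)|\,dy.
\end{equation}
The set $\Lambda_j=\{\lambda:4^j\le|z|<4^{j+1}\}$ has measure $O(4^j)$. The $L^2(\Lambda_j)$ norm of the last term is therefore at most $C\sum_{l\ge j}2^{(j-l)/2}\|f\|_{L^2(|y|\sim2^{-l})}$. The $\ell^2_j$ norm of this sequence is $O(\|f\|)$.

In the first term of \eqref{submean}, write $\hat u=-iR(z)f+\frac i2R(z)F\hat u$, where $R(z)$ is the free resolvent. Its kernel is $O(1+\log_+\frac1{|k||y-y'|})$, whose average over $|k||y|<1$ is bounded. So the second summand contributes at most $C\|F\hat u\|_{L^1_x}\lesssim\|F^{1/2}\hat u\|$, which is $O(\|f\|)$ in $L^2_\lambda$. For the first summand, let $f_l$ be the dyadic frequency pieces of $f$. Then
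\[
\sup_y\|R(z)f_l(y)\|_{L^2(\Lambda_j)}\lesssim2^{-|j-l|}\|f_l\|.
\]
For $|j-l|\le3$ this follows from \eqref{supx}. Otherwise it follows from Cauchy--Schwarz in $\xi$, since $||\xi|^2-z|\gtrsim\max(4^j,4^l)$. We average over $|y|<2^{-j}$, sum in $l$ and take the $\ell^2_j$ norm to conclude.
\end{proof}

\begin{lem}\label{wall}
Let $d=1$. There is $\gamma(N)<\infty$, with $\gamma(N)\to0$ as $N\to0$, such that
\[
\big\|Q_{\le N}\big(u(t)-S_D(t-s)u(s)\big)\big\|^2\le\gamma(N)^2\int_s^t\big(\|F^{1/2}u(t')\|^2+|u(t',0)|^2\big)dt'.
\]
In particular, $\sup_{t\ge0}\|Q_{\le N}(U(t)-S_D(t))\|\lesssim\gamma(N)$.
\end{lem}

\begin{proof}
Let $w=S_DQ_{\le N}g$ with $\|g\|=1$, and let $j(t)$ be the jump of $\partial_xw$ at $0$. Then $\partial_tw=i\partial_x^2w-ij\delta_0$, so
\[
\tfrac d{dt}\la u,w\ra=-\tfrac12\la Fu,w\ra+iu(t,0)\overline{j(t)}.
\]
By \eqref{dirich}, $\|j\|_{L^2}^2+\|w\|_\A^2\lesssim N+\int F\min(|x|,Nx^2)\,dx$, which tends to $0$ with $N$. Integrate in time and take the supremum over $g$. The last assertion follows from Lemma~\ref{kato}.
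\end{proof}

\subsection{Conclusion of the proof}

\emph{Part (1).} The homogeneous Strichartz estimates for $d\ge3$ were obtained in the proof of Lemma~\ref{kato}. For $d=2$ they follow from \eqref{incr} with $N=0$ and Lemma~\ref{CK}, since $q>2$. For $d=1$, write
\[
u=P_{>1}u+Q_{\le1}u+(P_{\le1}-Q_{\le1})u.
\]
Lemma~\ref{CK} controls the first two terms, by \eqref{incr} and Lemma~\ref{wall}. If $\varphi$ is the convolution kernel of $P_{\le1}$, then $P_{\le1}-Q_{\le1}$ has kernel $\varphi(|x|+|y|)$. So the $L^r_x$ norm of the third term is $O(\|\la x\ra^{-2}u(t)\|)$. This lies in $L^2_t\cap L^\infty_t$ by Lemma~\ref{kato}.

Since $U(t)^*g=\overline{U(t)\bar g}$, duality gives $\|\int_s^tU(t-s')G\,ds'\|\lesssim\|G\|_{\Y(s,t)}$. Lemma~\ref{CK} with $a=p'<2$ now bounds $D[G]$ in $L^q_tL^r_x$ and in $\A$.

\emph{Part (2).} By \eqref{high}, \eqref{passive} and Lemma~\ref{kato}, for large $N$ and $R$ we may replace $F^{1/2}Uf$ by $F^{1/2}\one_{|x|<R}v$, where $v=UP_{\le N}f$, with error at most $\eps\|f\|/2$. The generator $i\Delta-F/2$ commutes with $U$, so Lemma~\ref{kato} bounds both $v$ and $\Delta v$ in $L^2(\R^+\times\{|x|<2R\})$ by $C_{N,R}\|f\|$. Thus $v$ is bounded in $L^2_tH^1(|x|<R)$. Multiplication by $F^{1/2}$ is compact from $H^1(|x|<R)$ to $L^2$. Its composition with $1-\Pi$ is therefore as small as we wish for a suitable $\Pi$.

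\emph{Part (3).} By \eqref{incr}, $P_{>N}S(-s)U(s)g$ converges. For $d\ge2$ we take $N=0$. For $d=1$, \eqref{leak} and Lemma~\ref{wall} give
\[
\sup_s\|P_{\le N}U(s)g\|\lesssim\big(N^{1/8}+\gamma(\sqrt N)\big)\|g\|+\|Q_{\le\sqrt N}g\|\to0\qquad(N\to0),
\]
which proves the convergence.

For the other assertion, part (1) lets us assume that the Fourier transform of $g$ vanishes near $0$. Then $\|S(\cdot)S(s)g\|_{\X\cap\A}\to0$. By \eqref{passive}, $\|US(s)g\|_\A\to0$, and $(U-S)S(s)g\to0$ in $L^\infty_tL^2_x$. Interpolation with an admissible pair having $q<p$ gives convergence in $\X$.\qed

\section{Proofs of Propositions~\ref{propZ} and~\ref{propW}}

\subsection{The spectral radius of $Z$}

For a bounded self-adjoint operator $J$ on $L^2$, define
\[
\T(J)=\int_0^\infty U(t)^*\Big(\sum_kV_kJV_k\Big)U(t)\,dt,\qquad J_n=\T^n(1).
\]
The map $\T$ preserves order, and $\la J_1f,f\ra=\|Uf\|_\A^2\le\|f\|^2$. Hence $1\ge J_1\ge J_2\ge\dots\ge0$. Iterations of this kind are familiar for quantum dynamical semigroups \cite{CF}. The scattering theory of Lindblad equations in \cite{FFFS} uses the condition $\|J_1\|<1$, deduced there from a bound on the coupling. We show that a later iterate has norm below one, whatever the size of the noise.

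\begin{lem}\label{radius}
$\|J_n\|<1$ for some $n$.
\end{lem}

\begin{proof}
We first show that the closed subspace $\mathcal D=\bigcap_n\ker(1-J_n)$ is trivial. Let $f\in\mathcal D$. By \eqref{energy}, $U(t)f\to0$. For every $n$,
\[
\|f\|^2=\int_0^\infty\sum_k\la J_nV_kU(t)f,V_kU(t)f\ra dt\le\int_0^\infty\sum_k\|V_kU(t)f\|^2dt=\|f\|^2.
\]
Equality and continuity force $V_kU(t)f\in\mathcal D$ for all $k$ and $t\ge0$. Consequently
\[
\la J_nU(t)f,U(t)f\ra=\|Uf\|^2_{\A(t,\infty)}=\|U(t)f\|^2.
\]
So $\mathcal D$ is invariant under $U(t)$ and each $V_k$, and hence under $F$. Expanding $S(s)$ in a Dyson series around $U$ shows that $\mathcal D$ is invariant under $S(s)$ for $s\ge0$. Then $\|f\|=\|US(s)f\|_\A$, which tends to zero by Proposition~\ref{propU}(3).

By Lemma~\ref{kato} we can choose $\chi=\one_{|x|\le R}$ so that $\T(1-\chi)\le\frac14$. The map $f\mapsto F^{1/2}U\chi f$ is compact from $L^2$ to $L^2_{t,x}$, since $P_{\le N}\chi$ is compact and $\|UP_{>N}g\|_\A\le\nu(N)\|g\|$. Thus $\chi J_1$ is compact. We claim that for some $n$,
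\begin{equation}\label{gap}
\chi\le\tfrac14+n(1-J_n).
\end{equation}
Otherwise there are unit vectors $g_n$ with $\|\chi g_n\|^2>\frac14$ and $\la(1-J_n)g_n,g_n\ra\le1/n$. Then $(1-J_m)g_n\to0$ for every fixed $m$. Every weak limit point lies in $\mathcal D$, so $g_n\rightharpoonup0$. But then $\chi g_n=\chi J_1g_n+\chi(1-J_1)g_n\to0$, a contradiction.

Applying $\T$ to \eqref{gap} gives $J_1=\T(\chi)+\T(1-\chi)\le\frac12+n(J_1-J_{n+1})$. Hence $nJ_{n+1}\le\frac12+(n-1)J_1\le n-\frac12$.
\end{proof}

\subsection{Proof of Proposition~\ref{propZ}}

Let $\mathcal H$ be the Hilbert space of progressively measurable processes with norm $L^2_\omega\A$, modulo null elements. Put $q_J(w)=\E\int_0^\infty\sum_k\la JV_kw,V_kw\ra dt$. It\^o's isometry gives $q_J(Z[w])=q_{\T(J)}(w)$. Therefore $\|Z^n\|_{\mathcal H\to\mathcal H}^2\le\|J_n\|$, and Lemma~\ref{radius} implies $\sum_n\|Z^n\|<\infty$. In particular $1-Z$ is invertible, which gives existence.

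Let $h=Uf+D[G]$, and let $\iota$ be multiplication by $\one_{[0,\tau)}$. By stopping earlier and using monotone convergence, we may assume $\iota w\in\mathcal H$. Since $\iota Z\iota=\iota Z$, iterating the equation gives $\iota w=\sum_{n\ge0}\iota Z^n\iota h$. So $\|\iota w\|_{\mathcal H}\lesssim\|\iota h\|_{\mathcal H}$. The proposition now follows from Proposition~\ref{propU}(1) and \eqref{stochstr}.\qed

\subsection{Proof of Proposition~\ref{propW}}

Let $\Pi$ be given by Proposition~\ref{propU}(2) for a parameter $\eps'$. We estimate the terms of \eqref{damped} by that proposition, Lemma~\ref{CK} and It\^o's isometry, respectively. This gives
\[
\E\|(1-\Pi)F^{1/2}u\|^2_{L^2(0,\sigma;L^2)}\lesssim\eps'^2(M^2+K^{2\alpha}+K^2).
\]
Write $V_k=\beta_kF^{1/2}$ with $\sum\beta_k^2\le1$. By \eqref{stochstr}, we can fix $\eps'$ so that the part of $Z[u]$ generated by $(1-\Pi)F^{1/2}u$ contributes at most $\eps/2$.

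Let $(e_l)$ be an orthonormal basis of the range of $\Pi$. Put $\psi_l=F^{1/2}e_l$ and $y_l(s)=\one_{s<\sigma}\la u(s),\psi_l\ra$, so that $|y_l|\le\delta$ and $\|y_l\|_{L^2}\le K$. The rest of $Z[u]$ is the finite sum of the processes
\[
Z_l(t)=-i\sum_k\int_0^ty_l(s)U(t-s)\beta_ke_l\,dB_k.
\]
By Proposition~\ref{propU}(1), the function $a_l(t)=\sum_k\|U(t)\beta_ke_l\|_{L^p}^2$ lies in $L^{p/2}(\R^+)$. Now \eqref{BDG} in $L^p_x$ and Young's inequality give, for every $R$,
\[
\|Z_l\|_{L^p_\omega\X}^2\lesssim\big\|a_l*|y_l|^2\big\|_{L^{p/2}_{\omega,t}}\le\|a_l\|_{L^1(0,R)}\,\delta^{2-4/p}K^{4/p}+\|a_l\|_{L^{p/2}(R,\infty)}K^2.
\]
Choose $R$ large and then $\delta$ small.\qed

\section{Proof of Proposition~\ref{propD}}\label{sec:dnls}

By Lemma~\ref{stab}, it suffices to bound in $\X$ the maximal solution of $v=Uf+D[\N(v)]$. This solution is constructed as in the appendix, with $Z$ omitted, and it satisfies \eqref{energy}. So its lifespan splits into at most $1+M^2/\eps^2$ intervals $I$ with $\|v\|_{\A(I)}\le\eps$. We have to find $\eps=\eps(M)$ such that $\|v\|_{\X(I)}\le C(M)$ on any such interval. By time translation we may assume that $I$ starts at $0$.

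If $d\ge2$, the dual of \eqref{high} and Lemma~\ref{CK} give $\|D_0[Fv]\|_{\X(I)}\lesssim\eps$, and \eqref{FXbound} applies.

Let $d=1$, so that $p=6$. We will split $v$ into a long wave solving the Dirichlet NLS and a short wave solving the usual NLS. Put $K=K_0(\sqrt2M)$. By odd reflection, $K$ bounds the $\X$ norm of the solutions of both equations with data of norm at most $M$.

Suppose the claim fails. Then there is a sequence of solutions $v$, intervals $I=[0,T]$ and numbers $\eps\to0$ with
\[
\|v(0)\|\le M,\qquad\|v\|_{\A(I)}\le\eps,\qquad\|v\|_{\X(I)}=2K+1.
\]
We suppress the index of the sequence and take all norms on $I$. By Proposition~\ref{propU}(1), $v$ is bounded in every Strichartz norm. Hence $G=\N(v)$ is bounded in $L^1_tL^2_x$. For $\mu=(v(0),G)$ and a propagator $H$, write
\[
H*\mu=H(t)v(0)-i\int_0^tH(t-s)G(s)\,ds.
\]
We write $a\approx b$ if $a-b\to0$ in $L^\infty_tL^2_x$. All functions compared in this way are bounded in $L^4_tL^\infty_x$, so the convergence then also holds in $\X$ and in $L^5_tL^{10}_x$.

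\emph{Step 1: splitting the solution.} Let $L=\log(1/\eps)$. The number of disjoint bands $[N/L,2NL]$ that fit in $[\eps,\eps^{1/2}]$ tends to infinity. By orthogonality and the pigeonhole principle, we can choose one of them so that
\begin{equation}\label{freqgap}
\mu-P_{\le N/L}\mu-P_{>NL}\mu\to0\quad\text{in }L^2\times L^1_tL^2_x.
\end{equation}
Put $P=P_{\le N}$ and $Q=Q_{\le N\sqrt L}$, and define
\[
a=QS_D*\mu,\qquad b=(1-P)S*\mu.
\]
Since $\eps N^{-1/2}\to0$, the dual of \eqref{high} gives $(1-P)v\approx b$. Since $v=U*\mu$ and $N\sqrt L\to0$, Lemma~\ref{wall} gives $Qv\approx a$. By \eqref{freqgap} and \eqref{leak}, $a\approx Q_{\le N/\sqrt L}S_D*(P_{\le N/L}\mu)$. Another use of \eqref{leak} yields
\begin{equation}\label{alow}
a\approx P_{\le N/10}a.
\end{equation}
Therefore $Pv\approx PQv\approx Pa\approx a$, and so $v\approx a+b$.

\emph{Step 2: the two waves do not interact.} Let $g_1,g_2$ be unit vectors with Fourier supports in $|\xi|\ge NL$ and $|\xi|\le2N\sqrt L$. The standard bilinear estimate (Plancherel's theorem in $(t,x)$) bounds $Sg_1\cdot Sg_2$ by $C(NL)^{-1/2}$ in $L^2_{t,x}$. The Strichartz and Bernstein inequalities bound it by $C(N\sqrt L)^{1/2}$ in $L^6_{t,x}$. So its $L^3_{t,x}$ norm is $O(L^{-1/8})$.

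We have $b\approx S*(P_{>NL}\mu)$, and on each half-line $S_DQg$ is a free wave of frequency at most $2N\sqrt L$. Minkowski's inequality therefore gives
\begin{equation}\label{bilinear}
\sup_{\|g\|\le1}\big(\|b\cdot SPg\|_{L^3_{t,x}}+\|b\cdot S_DQg\|_{L^3_{t,x}}\big)\to0,\qquad\text{and hence}\qquad\|ab\|_{L^3_{t,x}}\to0.
\end{equation}
It follows that $\N(v)-\N(a)-\N(b)\to0$ in $\Y$.

\emph{Step 3: the equations for $a$ and $b$.} Since $\N$ is a quintic polynomial, \eqref{alow} and \eqref{leak} show that $(1-P)\N(a)$ and $(1-Q)\N(a)$ tend to zero in $L^1_tL^2_x$. Next, $\iint|\N(b)w|\le\|bw\|_{L^3}\|b\|_\X^4$ for any $w$. So \eqref{bilinear} and duality give
\[
QS_D*(0,\N(b))\approx0,\qquad PS*(0,\N(b))\approx0.
\]
Inserting these facts into the definitions of $a$ and $b$, we find
\[
a=S_D*\big(Qv(0),\N(a)\big)+o(1),\qquad b=S*\big((1-P)v(0),\N(b)\big)+o(1)\qquad\text{in }\X.
\]
By Lemma~\ref{stab}, $\|a\|_\X$ and $\|b\|_\X$ are at most $K+o(1)$. This contradicts $\|v\|_\X=2K+1$.\qed

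\section{Proof of Proposition~\ref{propS}}\label{sec:supp}

We cancel the noise by subtracting its delayed polygonal interpolation. This device is due to Millet and Sanz-Sol\'e \cite{MS}, and Zhang \cite{Zh} used it for critical NLS with smooth profiles. Here the profiles are only measurable, and the estimates must be uniform on a ball of $L^2$. For $T\le1$, define
\[
\|w\|_{\mathcal E}=\|w\|_{\X(0,T)}+\|\la x\ra^{-1}w\|_{L^2(0,T;H^{1/2})}.
\]
This space has martingale type $2$, and $\|\one_{t>s}S(t-s)g\|_{\mathcal E}\lesssim\|g\|$.

\begin{lem}\label{cancel}
For every $M$ there are $T\in(0,1]$ and $K$ with the following property. For every $\delta>0$ there is $\kappa>0$ such that, for each $\|f\|\le M$, with probability at least $\kappa$ we have $\tau_*>T$ and $\|u\|_{\X(0,T)}\le K$, and $\Gamma=u-Sf-D_0[\N(u)]$ satisfies
\begin{equation}\label{Gsmall}
\|\Gamma\|_{\mathcal E}\le1,\qquad\|\Gamma(T)\|_w+\int_0^T\|\Gamma(t)\|_w\,dt\le\delta.
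\end{equation}
\end{lem}

\subsection{Proof of Proposition~\ref{propS} assuming Lemma~\ref{cancel}}

It suffices to find $\delta$ such that, for $n\ge1/\delta$, every path as in the lemma that starts from $f_n$ satisfies $\|u(T)-\Psi(T)\phi\|_w\le\eps$. Suppose there is none. After relabelling, we get paths $u_n$ that violate this inequality, with data $f_n\rightharpoonup\phi$, and for which \eqref{Gsmall} holds with $\delta_n\to0$.

The functions $\Gamma_n$ are bounded in $L^\infty_tL^2_x$. By \eqref{Gsmall} and Rellich's theorem, they tend to zero in $L^2_tL^2_{\rm loc}$. The functions $u_n-\Gamma_n$ are bounded in $\mathcal E\cap L^\infty_tL^2_x$ by Lemma~\ref{CK}, and their time derivatives are bounded in $L^{p'}_tH^{-2}$. By the Aubin--Lions lemma, a subsequence of $u_n$ converges almost everywhere to some $u\in\X(0,T)$.

Then $\N(u_n)\rightharpoonup\N(u)$ in $\Y(0,T)$. So $u_n(t)-\Gamma_n(t)\rightharpoonup S(t)\phi+D_0[\N(u)](t)$ for every $t$. Thus $u$ solves NLS, and $u=\Psi(\cdot)\phi$ by uniqueness in $\X$. Since $\Gamma_n(T)\rightharpoonup0$, we get $u_n(T)\rightharpoonup\Psi(T)\phi$, a contradiction.\qed

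\subsection{Proof of Lemma~\ref{cancel}}

\emph{Step 1: change of measure.} Let $K=K_0(M)+2$. Fix $m\in\mathbb N$ and $h$ with $T/h\in\mathbb N$. Put $t_j=jh$, $I_j=[t_j,t_{j+1})$ and $\tilde I_j=I_{j-1}\cup I_j$. Define
\[
c_k(s)=\frac{B_k(t_j)-B_k(t_{j-1})}h\qquad(s\in I_j,\ 1\le j<T/h,\ k\le m),
\]
and $c_k(s)=0$ otherwise. Let $\xi_k=B_k-\int_0^\cdot c_k$ and $\zeta=\sum_kc_kV_k$. The Girsanov density $\exp(\int c\cdot dB-\frac12\int|c|^2)$ has mean one, as one sees by conditioning on successive blocks. So the $\xi_k$ are independent Brownian motions under a measure $\QQ$ that is equivalent to $\PP$ and does not depend on $f$.

Under $\QQ$, solve \eqref{snls} driven by $\xi$. Switch off the nonlinearity at the first time $\sigma$ when $\|u\|_{\X(0,t)}=K$, and put $G=\one_{t<\sigma}\N(u)$. Then $\|u(t)\|\le M$, $\|G\|_\Y\le K^\alpha$, and $u=Sf+D_0[G]+\Gamma$, where
\begin{equation}\label{Gamma}
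\Gamma(t)=\int_0^tS(t-s)\big(i\zeta-\tfrac12F\big)u\,ds-i\sum_k\int_0^tS(t-s)V_ku\,dB_k.
\end{equation}
From now on, expectations are taken under $\PP$. Constants may depend on $M$, but not on $f$, $T$ or $h$. Dependence on $m$ is indicated.

\emph{Step 2: $\E\|\Gamma\|_{\mathcal E}\lesssim T^{1/2}$ when $h\le h_0(m,T)$.} For $s\in\tilde I_j$ let
\[
r_j(s)=u(s)-S(s-t_{j-1})u(t_{j-1}),\qquad\rho_j=\sup_{\tilde I_j}\|r_j\|\le2M.
\]
Put $R=\sum_j\E\rho_j^2$ and $H=h\,\E\int_0^T\|\zeta u\|^2ds$. The equation and Doob's inequality give
\[
\E\rho_j^2\lesssim\E\|G\|^2_{\Y(\tilde I_j)}+h+h\,\E\int_{\tilde I_j}\|\zeta u\|^2ds.
\]
Since $p'<2$, summing gives $R\lesssim1+H$. We have $\|\zeta\|_{L^\infty}\lesssim|c|$, and on each $I_j$ with $j\ge1$ the vector $h^{1/2}c$ is standard Gaussian in $\R^m$. So $H,R\le C_m$.

To remove the dependence on $m$, note that for $s\in I_j$ the field $\zeta(s)$ is centred and independent of $\F_{t_{j-1}}$, with $\E\zeta(s,x)^2\le F(x)/h$. Therefore
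\[
h\,\E\|\zeta u(s)\|^2\lesssim1+\E\big(h|c(s)|^2\rho_j^2\big)\le1+C_m(\E\rho_j^2)^{1/2}.
\]
Since $h\sum_j(\E\rho_j^2)^{1/2}\le(hR)^{1/2}$, we conclude that $H\lesssim T$ and $R\lesssim1$ for small $h$.

For $s\in I_j$ put $\beta(s)=\E[\zeta u(s)\,|\,\F_{t_{j-1}}]=\E[\zeta r_j(s)\,|\,\F_{t_{j-1}}]$. Conditional Cauchy--Schwarz at each $x$ gives $\E\|\beta(s)\|^2\lesssim h^{-1}\E\rho_j^2$. Hence
\[
\E\|D_0[\beta]\|_{\mathcal E}\lesssim\E\|\beta\|_{L^1_tL^2_x}\lesssim(TR)^{1/2}.
\]
The $\mathcal E$-valued variables $D_0[\one_{I_j}(\zeta u-\beta)]$ are martingale differences, separately for even and odd $j$. So $\E\|D_0[\zeta u-\beta]\|^2_{\mathcal E}\lesssim H$. The other two terms of \eqref{Gamma} are $O(T^{1/2})$ in $L^2_\omega\mathcal E$, by Minkowski's inequality and \eqref{BDG}. This proves the claim of Step 2.

We now fix $T=T(M)$ so that $\PP(\|\Gamma\|_{\mathcal E}\le\eta_0(M))\ge3/4$ whenever $h\le h_0(m,T)$. On this event $\sigma>T$, by \eqref{FXbound}.

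\emph{Step 3: weak smallness.} Fix $\psi\in L^2$ and $k\le m$. For $s\le t\le T$ put $\psi_s=S(s-t)\psi$ and $\varphi_s=V_k\psi_s$. We claim that, as $h\to0$,
\begin{equation}\label{WZ}
\int_0^tc_k\la u,\varphi_s\ra ds-\int_0^t\la u,\varphi_s\ra dB_k+\frac i2\int_0^t\la V_ku,\varphi_s\ra ds\to0\quad\text{in }L^1(\PP),
\end{equation}
uniformly in $f$ and $t$. In this step constants may depend on $m$ and $\psi$. A single block contributes $O(h^{1/2})$, so we ignore the blocks at the two ends of $[0,t]$.

The paths $\varphi$ are equicontinuous and take values in a fixed compact subset of $L^2$. The map $g\mapsto(V_lg)_l$ is bounded from $L^2$ to $\ell^2(L^2)$, and $S(s)\to1$ uniformly on compact subsets of these spaces as $s\to0$. Put $z_{j,l}=\la V_lu(t_{j-1}),\varphi_{t_{j-1}}\ra$. For $s,s'\in\tilde I_j$ it follows that
\begin{equation}\label{freeze}
|\la u(s),\varphi_s\ra-\la u(t_{j-1}),\varphi_{t_{j-1}}\ra|+\big\|\la V_lu(s'),S(s'-s)\varphi_s\ra-z_{j,l}\big\|_{\ell^2_l}\lesssim\tilde\rho_j,
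\end{equation}
where $\tilde\rho_j=\rho_j+o(1)$ with a deterministic $o(1)$. By Step 2, $h\sum_j\E\tilde\rho_j^2\to0$.

In the first integral of \eqref{WZ}, write $u(s)=S(s-t_{j-1})u(t_{j-1})+r_j(s)$ on $I_j$. The first summand gives
\[
\sum_j\big(B_k(t_j)-B_k(t_{j-1})\big)\,\frac1h\int_{I_j}\la S(s-t_{j-1})u(t_{j-1}),\varphi_s\ra ds.
\]
This is an It\^o integral. By \eqref{freeze} and It\^o's isometry, it differs from $\int_0^t\la u,\varphi_s\ra dB_k$ by $o(1)$. For the second summand we use
\[
r_j(s)=-i\sum_l\int_{t_{j-1}}^sS(s-s')V_lu(s')\,d\xi_l(s')+O_{L^2}\big(h+\|G\|_{\Y(\tilde I_j)}\big).
\]
By H\"older's inequality in $j$, the error terms contribute at most
\[
Ch^{1/2}+C\,\E\Big(\sum_j|B_k(t_j)-B_k(t_{j-1})|^p\Big)^{1/p}\lesssim h^{1/2-1/p}.
\]
In the main term, replace $\la V_lu(s'),S(s'-s)\varphi_s\ra$ by $z_{j,l}$. Writing $d\xi_l=dB_l-c_l\,ds'$ and using \eqref{freeze}, It\^o's isometry and Cauchy--Schwarz, we see that this costs at most $Ch\sum_j(\E\tilde\rho_j^2)^{1/2}=o(1)$. What remains is $-i\sum_j\Theta_j$, where
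\[
\Theta_j=\sum_lz_{j,l}\int_{I_j}c_k(s)\big(\xi_l(s)-\xi_l(t_{j-1})\big)ds.
\]
Given $\F_{t_{j-1}}$, the integrand has mean $\delta_{kl}(1-(s-t_j)/h)$. So $\E[\Theta_j|\F_{t_{j-1}}]=\frac h2z_{j,k}$. Also $\E|\Theta_j|^2\lesssim h^2$. Orthogonality among even and among odd indices gives $\sum_j\Theta_j=\frac h2\sum_jz_{j,k}+O(h^{1/2})$ in $L^2(\PP)$. With \eqref{freeze}, this proves \eqref{WZ}.

Multiply \eqref{WZ} by $i$, sum over $k\le m$ and compare with \eqref{Gamma}. The first $m$ modes cancel, together with their share of the It\^o correction. With $F_m=\sum_{k>m}V_k^2$, we obtain
\[
\limsup_{h\to0}\ \sup_{f,t}\E|\la\Gamma(t),\psi\ra|\le M\sup_{|s|\le1}\big(\|F_m^{1/2}S(s)\psi\|+\|F_mS(s)\psi\|\big).
\]
The right side tends to zero as $m\to\infty$, by dominated convergence and compactness.

\emph{Step 4: conclusion.} We have $\|\Gamma(t)\|\le2M+CK^\alpha$, so only finitely many $b_l$ matter in $\|\Gamma(t)\|_w$. Given $\delta$, we can therefore choose $m$ and then $h\le h_0(m,T)$ so that the second inequality of \eqref{Gsmall} has $\PP$-probability at least $3/4$ for every $f$. By Step 2, the event in the lemma then has $\PP$-probability at least $1/2$. Since $\PP\ll\QQ$, its $\QQ$-probability is at least some $\kappa>0$ independent of $f$. Under $\QQ$, the process $u$ up to time $\sigma$ has the law of the solution of \eqref{snls}.\qed

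\section{Proof of Proposition~\ref{sharp}}\label{sec:sharp}

We first note that solutions are global whenever $F$ is bounded. On a short interval $[0,T]$, the two terms of \eqref{duhamel} that come from the noise are $O(T^{1/2}\|u\|_{L^2_\omega L^\infty_tL^2_x})$ in $L^2_\omega(\X\cap L^\infty_tL^2_x)$. So the construction in the appendix applies on such intervals. For $T=T(M)$ small, \eqref{FXbound} bounds $\|u\|_{\X(0,T\wedge\tau_*)}$ with probability at least $1/2$. The argument for \eqref{geom} gives $\tau_*>T$, and one iterates.

Let $0\le\chi\le1$ be smooth and positive exactly on $1<|x|<2$. Put $R_j=10^j$, $x_j=(4R_j,0,\dots,0)$ and $a_j^2=\min(\vartheta(R_j),j)/37$. Define
\[
V(x)=\sum_{j\ge1}\frac{a_j}{R_j}\,\chi\Big(\frac{x-x_j}{R_j}\Big).
\]
The ball $|x-x_j|\le2R_j$ lies in $2R_j\le|x|\le6R_j$. So these balls are disjoint, and $V$ obeys the required bound.

Suppose that the first bound of \eqref{tail} holds with $q=r=p$. Taking expectations in \eqref{damped} gives $Uf=\E u-\E D[\N(u)]$. Hence $\|Uf\|_{\X(0,T)}\le C\|f\|+C_T\|f\|^\alpha$ for small $f$, with $C$ independent of $T$. By linearity, $\|Uf\|_\X\le C\|f\|$ for all $f$.

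This estimate is invariant under translation and scaling. It therefore holds, with the same $C$, for the propagators $U_j$ associated with $F_j(x)=R_j^2F(x_j+R_jx)$. Note that $F_j=a_j^2\chi^2$ on $|x|<2$.

Let $\phi$ be a Dirichlet eigenfunction of the unit ball with eigenvalue $\lambda_1$, extended by zero, and let $u_j=U_j\phi$. Fix $z$ with $\operatorname{Im}z>0$. Pairing \eqref{resolvent} with $\hat u_j(z)$ shows that $\|\hat u_j\|^2_{H^1}+\int F_j|\hat u_j|^2$ is bounded. Since $a_j\to\infty$, every weak limit of $\hat u_j(z)$ vanishes on $1<|x|<2$. In the unit ball it therefore solves the Dirichlet problem, and equals $-i\phi/(\lambda_1-z)$. By uniqueness of the Laplace transform, $u_j$ converges weakly to $e^{-i\lambda_1t}\phi$ on $\R^+\times\{|x|<1\}$. This limit is not in $L^p$, which contradicts the uniform bound.\qed

\appendix

\section{Proof of Lemma~\ref{stab}}

Let $\eta\le\delta$ be small in terms of $C_0$. Let $\sigma$ be the first time when $\|u-v\|_{\X(0,t)}=\eta$, and $\tau_j$ the first time when $\|v\|^p_{\X(0,t)}=j\eta^p$, both capped at $\tau$. Put $a_j=\|u-v\|_{L^2_\omega\X(0,\sigma\wedge\tau_j)}\le\eta$. We have $|\N(u)-\N(v)|\lesssim(|v|+|u-v|)^{\alpha-1}|u-v|$. Using this separately before and after $\tau_j$, we get
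\[
a_{j+1}\le\eps+C_ja_j+CC_0\eta^{\alpha-1}a_{j+1},\qquad a_0=0.
\]
The last term can be absorbed, so $a_j\le C_j'\eps$. Fix $j>(K/\eta)^p$. On the event in the lemma, $\tau_j=\tau$ and $\|u-v\|_{\X(0,\sigma)}=\eta$. So its probability is at most $a_j^2/\eta^2$.\qed

\section{Proof of Proposition~\ref{local}}

We use the truncation of \cite{dBD}. Let $\theta$ be Lipschitz, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and put $\theta_u(t)=\theta(\|u\|_{\X(0,t)}/\eta)$. Then
\[
\|\theta_u\N(u)-\theta_v\N(v)\|_\Y\lesssim\eta^{\alpha-1}\|u-v\|_\X.
\]
To see this, suppose that the norm of $u$ reaches $2\eta$ no later than that of $v$, and write the difference as $\theta_u(\N(u)-\N(v))+(\theta_u-\theta_v)\N(v)$.

Send $u$ to the solution of $w=Uf+D[\theta_u\N(u)]+Z[w]$. By Proposition~\ref{propZ}, this map is a contraction on the progressively measurable elements of $L^2_\omega\X$, for a small $\eta$ independent of $f$. Its fixed point is continuous in $L^2$, and is a measurable function of $f$ and the noise. It solves \eqref{damped} up to the first time $\tau_1$ when its $\X$ norm equals $\eta$.

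Restart at $\tau_1$ with the shifted Brownian motions and repeat. We obtain times $\tau_j\uparrow\tau_*$, and $\|u\|_{\X(0,\tau_*)}=\infty$ if $\tau_*<\infty$. Proposition~\ref{propZ} and Lemma~\ref{stab} with $\eps=0$ give pathwise uniqueness. Uniqueness and the measurable dependence give the strong Markov property.

Finally, apply It\^o's formula to $\|P_{\le N}u\|^2$ up to $\tau_j\wedge t$, and let $N\to\infty$. The Laplacian does not contribute. The nonlinear and martingale terms vanish in the limit, because $\la\N(u),u\ra$ and $\la V_ku,u\ra$ are real. The quadratic variation $\sum_k\|V_ku\|^2$ cancels the damping $-\la Fu,u\ra$. So the mass is conserved.\qed

\end{document}
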